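\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\p}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Imp}{Imp}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sgn}{sgn}

\title[Cremona groups and fibrations]{Cremona groups that are not generated by maps preserving a fibration}
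\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the complex Cremona group $\Bir(\p^n)$ is not generated by the maps that preserve a fibration, when $n=4$ and when $n$ is sufficiently large. No condition is imposed on the fibrations, and the quotient by all these maps surjects onto a free abelian group of uncountable rank. In large dimension, the proof rests on the construction of rational terminal Fano varieties with class group of rank two and arbitrarily large $\alpha$-invariant.
\end{abstract}
\maketitle

\section{Introduction}
All varieties in this text are complex. A \emph{fibration} of $\p^n$ is a dominant rational map $\pi\colon\p^n\dashrightarrow B$ with $0<\dim B<n$. An element $f$ of the Cremona group $\Bir(\p^n)$ \emph{preserves} it if $\pi f=\bar f\pi$ for some $\bar f\in\Bir(B)$. By Stein factorisation, we can and will assume that general fibres are irreducible. A map that preserves some fibration is called \emph{imprimitive} \cite{Zha09}. We denote by
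$$\Imp_n\subset\Bir(\p^n)$$
the subgroup generated by the imprimitive maps, which is normal.

This subgroup contains the de Jonqui\`eres maps, the monomial maps, the elements of finite order and the connected algebraic subgroups. In particular it contains the group $G_n$ generated by $\Aut(\p^n)$ and the standard involution, so $\Imp_2=\Bir(\p^2)$ by the Noether--Castelnuovo theorem.

\bigskip

For $n\ge3$, H.~Hudson and I.~Pan showed that $\Aut(\p^n)$ and finitely many other elements never generate $\Bir(\p^n)$ \cite{Hud27,Pan99}. The maps that they use are imprimitive. In their study of $G_n$, J.~Blanc and I.~Hed\'en record the resulting problem \cite[Section~7]{BH15}: is $\Imp_n$ equal to $\Bir(\p^n)$?

Several smaller families have since been shown not to generate. This is the case for linear and de Jonqui\`eres maps if $n\ge3$, by J.~Blanc, S.~Lamy and S.~Zimmermann \cite{BLZ21}. It is the case for elements of finite order if $n\ge4$, by H.-Y.~Lin and E.~Shinder \cite{LS24} and by J.~Blanc, J.~Schneider and E.~Yasinsky \cite{BSY22}. The homomorphisms behind these results do not vanish on $\Imp_n$ in general. Those of \cite{BLZ21} and \cite{BSY22} detect maps preserving a conic bundle or a Severi--Brauer fibration, and the motivic invariant of \cite{LS24} detects products $\psi\times\mathrm{id}$. We show that the problem has a negative answer.

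\begin{theorem}\label{Thm:Main}
There is an integer $n_0$ such that the following hold for $n=4$ and for every $n\ge n_0$.\\
$(1)$ There is a surjective homomorphism from $\Bir(\p^n)$ onto a free abelian group of rank $2^{\aleph_0}$ that vanishes on every imprimitive map.\\
$(2)$ The group $\Bir(\p^n)$ is not generated by the maps preserving a fibration, even together with countably many other elements.
\end{theorem}

\begin{remark}
The integer $n_0$ is effective but very large: the proof allows $n_0=10^{40000}$. The cases $n=3$ and $5\le n<n_0$ are not settled here.
\end{remark}

In large dimension, the homomorphism comes from special Fano models of $\p^n$. If $E$ is a prime divisor over a variety $X$, we write $v_E$ for its valuation and $A_X(E)$ for its log discrepancy (one plus the discrepancy).

\begin{theorem}\label{Thm:Fano}
Let $\alpha\ge5$ be an integer. For every sufficiently large $n$, there are $2^{\aleph_0}$ pairwise non-isomorphic rational Fano varieties $X$ of dimension $n$ with the following properties.\\
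$(1)$ The class group $\Cl(X)$ has rank $2$.\\
$(2)$ Every exceptional prime divisor $E$ over $X$ satisfies $A_X(E)\ge2$. In particular, $X$ is terminal.\\
$(3)$ The pair $(X,\alpha D)$ is log canonical for every effective $D\sim_\Q-K_X$.
\end{theorem}

A Fano variety with class group of rank one that satisfies (2) and (3) is birationally superrigid, by the Noether--Fano inequality \cite{Cor95}. In rank two, the same method shows that such a variety is a \emph{wall}: it divides the linear systems into two sides, and distinct walls do not meet. Counting with signs the walls crossed by a map gives a homomorphism, which vanishes on $\Imp_n$. Walls play the role of the Sarkisov links that occur in no relation, used by Lamy and Zimmermann \cite{LZ20} and by S.~Zikas \cite{Zik23}. Those links are involutions, hence imprimitive. The difficulty is to find a wall with a copy of $\p^n$ on each side and no symmetry exchanging the sides. Ours are finite quotients of triple covers of $\p^n$ that have two fibrations in projective spaces.

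In dimension four we argue differently. We show that the part of the Lin--Shinder invariant given by K3 surfaces of Picard number one vanishes on $\Imp_4$. It follows that a very general quartic transformation of B.~Hassett and K.-W.~Lai \cite{HL18} is not a product of imprimitive maps.

\bigskip

Section~\ref{Sec:Walls} constructs the homomorphism given by walls. Sections~\ref{Sec:Group} and~\ref{Sec:Jets} contain two estimates of singularities, for invariant divisors and for a discriminant. They are combined in Section~\ref{Sec:Triple}, where we prove Theorem~\ref{Thm:Fano}, and Theorem~\ref{Thm:Main} for large $n$. Section~\ref{Sec:Four} treats dimension four.

\section{Walls and imprimitive maps}\label{Sec:Walls}
We fix $n\ge2$. A \emph{model} is a normal projective variety with a birational map to $\p^n$. Two models are equal if the induced map between them is an isomorphism.

A non-constant rational map from $\p^n$ to a projective space defines a \emph{mobile system}, that is, a linear system without fixed component on each model. A \emph{boundary} is a non-zero formal combination $M$ of mobile systems with non-negative rational coefficients. It has a class $M_X\in\Cl(X)_\Q$ on each model $X$. The group $\Bir(\p^n)$ acts on models and on boundaries.

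\begin{definition}
A \emph{wall} is a model $X$ such that $-K_X$ is $\Q$-Cartier and ample, $\dim\Cl(X)_\Q=2$, and
$$2v_E(D)<A_X(E)-1$$
for every effective $D\sim_\Q-K_X$ and every exceptional prime divisor $E$ over $X$.

A boundary $M$ \emph{lies on} the wall $X$ if $M_X\in\Q K_X$. After scaling we then have $M_X=-K_X$, in which case we say that $M$ is \emph{normalised on $X$}.
\end{definition}

The varieties of Theorem~\ref{Thm:Fano} are walls, as $\frac25A<A-1$ for $A\ge2$.

Let $M$ be normalised on a wall $X$, and let $p\colon Z\to X$ be a resolution on which the systems of $M$ are free. Applying the definition to general members of these systems, we find
\begin{equation}\label{Eq:NF}
K_Z+M_Z\sim_\Q E_1,\qquad K_Z+2M_Z\sim_\Q p^*(-K_X)+E_2,
\end{equation}
where $E_1$ and $E_2$ are effective, and the components of each are exactly the $p$-exceptional prime divisors.

\begin{lemma}\label{Lem:Disjoint}
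$(1)$ If $M$ and $M'$ are normalised on walls $X$ and $X'$, and $M'\le2M$ coefficientwise, then $X=X'$. In particular, a boundary lies on at most one wall.

$(2)$ The segment between two boundaries meets only finitely many walls.
\end{lemma}
\begin{proof}
$(1)$ Take a common resolution $Z$ on which the systems of $M$ are free, and write $K_Z+M'_Z\sim_\Q E'_1$ as in \eqref{Eq:NF}. Represent $(2M-M')_Z$ by a combination $N$ of general members. Then $E_1'+N\sim_\Q p^*(-K_X)+E_2$. As $E_2$ is $p$-exceptional, this forces $E'_1+N\ge E_2$, so every divisor of $Z$ that is exceptional over $X$ is exceptional over $X'$. Both sets of exceptional divisors have $\dim\Cl(Z)_\Q-2$ elements, so they are equal. Thus $X\dashrightarrow X'$ is an isomorphism in codimension one. It identifies the anticanonical rings, and is therefore an isomorphism.

$(2)$ Suppose that $a_iM+b_iM'$ is normalised on $X_i$, for infinitely many distinct walls $X_i$. On a wall, the coefficients of an effective $D\sim_\Q-K_X$ are less than $\frac12$, as one sees by blowing up subvarieties of codimension two. So the sequences $(a_i)$ and $(b_i)$ are bounded. After extraction, each of them is non-increasing or has a positive limit. There are then $i<j$ with $a_j\le2a_i$ and $b_j\le2b_i$, which contradicts (1).
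\end{proof}

\begin{lemma}\label{Lem:Base}
Let $M$ be a boundary pulled back from the base of a fibration whose general fibre is not of general type. Then $M$ lies on no wall.
\end{lemma}
\begin{proof}
Otherwise, after scaling, $K_Z+2M_Z$ is big by \eqref{Eq:NF}. We can assume that the fibration is a morphism on $Z$. The restriction of this class to a general fibre $F$ is $K_F$, which would then be big.
\end{proof}

The K3 case of the next lemma will only be used in Section~\ref{Sec:Four}.

\begin{lemma}\label{Lem:Function}
Let $f\in\Bir(\p^n)$ preserve a fibration whose very general fibre is of general type, or is birational to a K3 surface of Picard number one. Then $f$ fixes a non-constant rational function.
\end{lemma}
\begin{proof}
For a very general fibre $F$, the group $\Bir(F)$ is finite. Moreover, $F$ has a birationally intrinsic linear system that maps it birationally onto a subvariety $\bar F\subset\p^N$: take a sufficiently divisible multiple of the canonical class, or of the ample generator of the K3 surface. These systems are defined on the generic fibre. Choosing a basis of sections there, we get a rational map
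$$\psi\colon\p^n\dashrightarrow\mathrm{Hilb}(\p^N)\times\p^N$$
that sends $x\in F$ to $\bar F$ and the image of $x$. For $x$ very general, $\psi(x)$ and $\psi(f(x))$ lie in the same orbit of $\PGL(N+1)$.

Let $T$ be the closure of the union of the orbits that meet the image of $\psi$. If $T$ had a dense orbit, any two general points of $\bar F$ would be related by an automorphism of $\bar F$, which is impossible. By Rosenlicht's theorem, $T$ has a non-constant invariant rational function. Its pull-back by $\psi$ is defined, non-constant and fixed by $f$.
\end{proof}

A wall $X$ is \emph{orientable} if $\Aut(X)$ preserves the orientations of the line $\Cl(X)_\Q/\Q K_X$. Let $\mathcal W$ be the set of isomorphism classes, as abstract varieties, of orientable walls, and choose an orientation for each class. A boundary $M$ then has a sign $\sgn_X(M)\in\{-1,0,1\}$ for each orientable wall $X$. We put
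$$d(M,M')=\frac12\sum_X\bigl(\sgn_X(M')-\sgn_X(M)\bigr)[X]\in\tfrac12\Z^{(\mathcal W)}.$$
Only walls that meet the segment from $M$ to $M'$ contribute, so the sum is finite. Clearly $d(M,M')+d(M',M'')=d(M,M'')$, and $d(fM,fM')=d(M,M')$ for $f\in\Bir(\p^n)$.

\begin{proposition}\label{Prop:Phi}
The element $\Phi(f)=d(M,fM)$ does not depend on the boundary $M$. It defines a homomorphism $\Phi\colon\Bir(\p^n)\to\Z^{(\mathcal W)}$ that vanishes on $\Imp_n$.
\end{proposition}
\begin{proof}
The two identities above give the independence of $M$, and then $\Phi(fg)=d(M,gM)+d(gM,fgM)=\Phi(g)+\Phi(f)$. A pencil of hyperplanes and its images lie on no wall by Lemma~\ref{Lem:Base}, so the values of $\Phi$ are integral.

Let $f$ preserve a fibration. If the fibres are not of general type, take $M$ pulled back from the base. The whole segment from $M$ to $fM$ is then pulled back from the base, so it meets no wall. If the fibres are of general type, Lemma~\ref{Lem:Function} gives a pencil $M$ with $fM=M$. In both cases $\Phi(f)=0$.
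\end{proof}

\begin{lemma}\label{Lem:Cross}
Let $X$ be an orientable wall, and let $N_1,N_2$ be boundaries whose classes on $X$ are not big and have opposite non-zero signs. Then $d(N_1,N_2)=\pm[X]$.
\end{lemma}
\begin{proof}
Let $M_0=\frac1k|-kK_X|$, with $-kK_X$ very ample. It suffices to show that $X$ is the only wall that meets the segment from $M_0$ to $N_i$. Let $aN_i+bM_0$ be normalised on a wall $X'$. Pushing the first formula of \eqref{Eq:NF} for $X'$ forward to $X$, we see that $a(N_i)_X-(1-b)(-K_X)$ is effective. As $(N_i)_X$ is not big, we have $b\ge1$. Hence $M_0\le aN_i+bM_0$, and $X'=X$ by Lemma~\ref{Lem:Disjoint}.
\end{proof}

\section{Invariant divisors of projective space}\label{Sec:Group}
From here to the end of Section~\ref{Sec:Triple}, we fix an integer $\alpha\ge5$ and put $r=180\alpha$. Let $\Gamma_i$ be the group of monomial matrices, acting on $C_i=\C^i$, whose non-zero entries are $(i+1)$-th roots of unity. It is generated by reflections. We put
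$$G=\Gamma_r\times\Gamma_{r+1},\qquad\gamma=|G|.$$
This group does not depend on $n$. For $n$ large, we write $n+1=rt+(r+1)t'$ with $t,t'\ge n/(3r)$. We denote by $P\simeq\p^n$ the space of lines in the representation
$$C=C_r^{\oplus t}\oplus C_{r+1}^{\oplus t'}.$$
Since $r+1$ and $r+2$ are coprime, no element $g\ne1$ of $G$ is scalar on $C_r\oplus C_{r+1}$. The fixed scheme of $g$ in $P$ is thus a disjoint union of linear subspaces of codimension at least $t_0=\min(t,t')$.

The use of invariant multiplier ideals in the next proof is standard in the study of exceptional quotient singularities \cite{CS11}.

\begin{lemma}\label{Lem:Alpha}
Let $D$ be a $G$-invariant effective $\Q$-divisor on $P$. Every prime divisor $E$ over $P$ satisfies $v_E(D)\le\frac2r\deg(D)A_P(E)$.
\end{lemma}
\begin{proof}
We can assume that $\deg D=1$. The multiplier ideal $\mathcal J=\mathcal J(rD)$ is $G$-invariant, and $v_E(\mathcal J)>rv_E(D)-A_P(E)$. Nadel vanishing \cite[Section~9.4]{Laz04} gives $H^i(P,\mathcal J(r-i))=0$ for $i>0$, so $\mathcal J(r)$ is globally generated.

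We divide the coordinates of $C$ into $2r+1$ packets, according to the character by which the diagonal subgroup of $G$ acts on them. Two monomials of degree $r$ with the same character have the same degree in each packet. So $H^0(P,\mathcal J(r))$ contains a form $h\neq0$ that is homogeneous in each packet. The product $\tilde h=\prod_{g\in G}gh$ has degree $r\gamma$. It has the same degree in each of the first $r$ packets, and also in each of the last $r+1$. Hence it has degree at most $\gamma$ in each variable.

Such a polynomial has log canonical threshold at least $1/\gamma$ at each point of a standard affine chart. Indeed, translations preserve the bound on the degrees, and one can then degenerate to a monomial by a one-parameter subgroup of the torus. Therefore
$$\gamma\bigl(rv_E(D)-A_P(E)\bigr)\le v_E(\tilde h)\le\gamma A_P(E).\qedhere$$
\end{proof}

\section{Jets of invariant tensors and the discriminant}\label{Sec:Jets}
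We write $n=2m-5+I$ with $I\in\{2,3\}$, and $m-3=s\gamma+a$ with $0\le a<\gamma$. We consider the representations
$$\Lambda=\C[G]^{\oplus s}\oplus\C^a,\qquad V=\Lambda\oplus\C^3,$$
of dimensions $m-3$ and $m$, where $G$ acts trivially on $\C^a$ and $\C^3$. We assume that $n$ is so large that
\begin{equation}\label{Eq:nu}
\nu:=\min(s,t_0)-5\gamma^2(5\gamma+72)\ge20\gamma.
\end{equation}
Our varieties will depend on an element $\theta=(\ell,\tau)$ of the vector space
$$\T=\Hom_G(C\otimes V,\Lambda)\oplus\Hom_G\bigl(C\otimes\textstyle\bigwedge^2V\otimes V,\C\bigr).$$
For $y\in C$, it gives linear maps $\ell_y\colon V\to\Lambda$ and $\tau_y\colon\bigwedge^2V\otimes V\to\C$.

Let $F$ be the product of $P$ with a variety of flags in $V$ whose largest member $U$ has dimension $j\le4$. Let $\E$ be the vector bundle on $F$ with fibres
$$\Hom(y\otimes U,\Lambda)\oplus\bigl(y\otimes\textstyle\bigwedge^2U\otimes U\bigr)^*.$$
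Each $\theta\in\T$ restricts to a section of $\E$. These sections need not generate $\E$, so Bertini's theorem does not apply. We show that conditions on them nevertheless have the expected codimension, even on jets.

Let $R=\C[\epsilon]/(\epsilon^k)$ with $k\ge1$. All dimensions are taken over $\C$. For $x\in F(R)$, let $c(x)$ be the dimension of the cokernel of the restriction $\T\otimes R\to\E_x$.

\begin{proposition}\label{Prop:Expected}
Let $\mathcal C\subset\E(R)$ be a constructible set that has codimension at least $q$ in each fibre $\E_x$. Then
$$\{(x,\theta)\in F(R)\times(\T\otimes R)\mid\theta|_x\in\mathcal C\}$$
has codimension at least $q$, and its part where $c(x)>0$ has codimension at least $q+\nu$.
\end{proposition}
\begin{proof}
Over a given $x$, the codimension is at least $q-c(x)$. It thus suffices to show that for each $c>0$, the locus $\{c(x)=c\}$ has codimension at least $c+\nu$ in $F(R)$.

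A point $x$ gives a vector $y\in C\otimes R$, non-zero modulo $\epsilon$, and a free direct summand $U\subset V\otimes R$. On $\bigoplus_{g\in G}U$ we define two maps by
$$\mu\bigl((u_g)\bigr)=\sum gu_g,\qquad\mu'\bigl((u_g)\bigr)=\sum gy\otimes gu_g.$$
Let $N,N'$ be their kernels, of dimensions $\kappa,\kappa'$. Let $b\le k$ be the largest integer such that the point $[y]$ is fixed modulo $\epsilon^b$ by some $g\ne1$. We will use that $R$ is self-injective, so that $R$-duality is exact and preserves dimensions.

$a)$ \emph{We have $c(x)\le(s+\gamma)\kappa'+72\kappa$.} An equivariant map $C\otimes V\to\C[G]$ is the same as a linear form on $C\otimes V$, and its restriction to $y\otimes U$ is given by the transpose of $\mu'$. So each regular summand of $\Lambda$ contributes $\kappa'$ to $c(x)$. Each trivial summand is a quotient of $\C[G]$, and contributes at most $\kappa'$.

As $\epsilon^\kappa N=0$, the map $(u_g)\mapsto\epsilon^\kappa u_1$ factors through the image of $\mu$. It extends to a map $\rho\colon V\otimes R\to U$ that is equal to $\epsilon^\kappa$ on $U$ and to $0$ on $gU$ for $g\ne1$. Given a form $\sigma$ on $\bigwedge^2U\otimes U$, choose $\xi\in C^*\otimes R$ with $\xi(y)=1$ and sum the $G$-translates of $\xi\otimes\rho^*\sigma$. The result is invariant and restricts to $\epsilon^{3\kappa}\sigma$. The second summand of $\E$ has rank at most $24$, so it contributes at most $72\kappa$.

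$b)$ \emph{The locus with given $\kappa$ and $b$ has codimension at least $(s-4\gamma)\kappa+t_0b$.} The condition on $y$ has codimension at least $t_0b$, by the description of the fixed schemes. For the condition on $U$ we pass to frames $R^j\to V\otimes R$, so that $N$ becomes a submodule of $R^{j\gamma}$. Building composition series, one sees that the submodules of dimension $\kappa$ form a family of dimension at most $j\gamma\kappa$. In each regular summand of $V$, the coefficient of $1\in G$ in $\mu$ is a linear form on $R^{j\gamma}$. These $s$ forms vary freely with the frame. Their vanishing on a given $N$ thus imposes $s\kappa$ conditions.

$c)$ \emph{The number $\delta=\kappa-\kappa'$ is non-negative, and $\kappa\le5\gamma^2(\delta+b)$.} For $\xi\in C^*\otimes R$, let $D_\xi$ be the diagonal operator $(u_g)\mapsto(\xi(gy)u_g)$. Since $\mu D_\xi=(\xi\otimes\mathrm{id})\mu'$, we have $D_\xi N'\subset N$. For a general $\xi_0$, the operator $D_{\xi_0}$ is invertible. So $\delta\ge0$ and $\epsilon^\delta N\subset D_{\xi_0}N'$. It follows that all the operators $\epsilon^\delta D_{\xi_0}^{-1}D_\xi$ preserve $N'$.

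Fix $g\in G$. For each $h\ne g$, the definition of $b$ gives a form $\xi$ with $\xi(hy)=0$ and $\xi(gy)=\epsilon^b$. The product of the corresponding $\gamma-1$ operators is, up to a unit, $\epsilon^{(\gamma-1)(\delta+b)}$ times the projection onto the summand of index $g$. It preserves $N'$, which meets that summand only in $0$, so it kills $N'$. As $g$ is arbitrary, $\epsilon^{\gamma(\delta+b)}N'=0$. This gives $\kappa'\le4\gamma^2(\delta+b)$, and the claim follows.

By $a)$, $b)$ and $c)$, the codimension of a stratum with given $c,\kappa,\kappa',b$ exceeds $c$ by at least
$$s\delta+t_0b-(5\gamma+72)\kappa\ge\nu(\delta+b).$$
If $c>0$, then $\kappa>0$ and thus $\delta+b\ge1$.
\end{proof}

We now attach a cubic polynomial to $\theta$. Fix volume forms on $V$ and $\Lambda$. The maximal minors of $\ell_y$ form an element $\omega_y\in\bigwedge^3V$. If $\ell_y$ is surjective, then $\omega_y=u_1\wedge u_2\wedge u_3$ for a basis of $U_y=\ker\ell_y$; otherwise $\omega_y=0$. Contracting $\omega_y$ with $\tau_y$ gives an endomorphism of $V$,
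$$\phi_y(u)=\tau_y(u_2\wedge u_3,u)\,u_1+\tau_y(u_3\wedge u_1,u)\,u_2+\tau_y(u_1\wedge u_2,u)\,u_3.$$
It is polynomial in $(y,\theta)$, of degree $m-2$ in $y$, and is $G$-equivariant because $\det V=\det\Lambda$. If $\ell_y$ is surjective, the image of $\phi_y$ lies in $U_y$, and
\begin{equation}\label{Eq:phi}
u'\wedge u''\wedge\phi_y(u)=\tau_y(u'\wedge u'',u)\,\omega_y\qquad\text{for }u,u',u''\in U_y.
\end{equation}
In the same way, whenever $U$ has rank $3$, we identify forms on $\bigwedge^2U\otimes U$ with endomorphisms of $U$, up to an invertible scalar.

The characteristic polynomial of $\phi_y$ is $w^{m-3}\chi_y(w)$, with $\chi_y$ a monic cubic. Let $\mathcal D\subset P\times\T$ be defined by the discriminant of $\chi$. We apply Proposition~\ref{Prop:Expected} with $k=1$. With $\Gr(4,V)$, it shows that $\ell_y$ is surjective outside codimension $4$ in $P\times\T$. With $\Gr(3,V)$, it then shows that the discriminant is not identically zero.

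\begin{proposition}\label{Prop:Disc}
For $\theta\in\T$ general, the discriminant $\Delta\subset P$ of $\chi$ is such that $(P,\frac59\Delta)$ is log canonical.
\end{proposition}
\begin{proof}
It suffices to prove that $(P\times\T,\frac59\mathcal D)$ is log canonical. By \cite{ELM04}, this holds if, for each $i$, the arcs along which $\mathcal D$ has order $i$ form a cylinder of codimension at least $\frac59i$.

Along such an arc, $\ell_y$ has elementary divisors $\epsilon^{e_1},\dots,\epsilon^{e_{m-3}}$ with $e_1\ge e_2\ge\cdots$, and its kernel $U$ is a direct summand of rank $3$ of $V[[\epsilon]]$. Put $e=\sum e_j$, and let $d$ be the order of the discriminant of $\tau_y|_U$. Since $\omega_y$ has order $e$, we have $i=6e+d$. Consider the cylinder of arcs with given $e_1,\dots,e_{m-3},d$, and let $q$ be its codimension. We put $z=\dim(P\times\T)$. For every $k$, the truncations of these arcs modulo $\epsilon^k$ form a set of dimension at least $kz-q$.

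$a)$ \emph{We have $q\ge4e$.} We can assume that $e>0$, and we take $k=e_1$. The kernel of $\ell_y$ on $V\otimes R$ has dimension $3k+e$ and contains a free direct summand of rank $4$. So the points of $\Gr(4,V)(R)$ killed by $\ell_y$ form a set of dimension $4(3k+e)-16k=4e-4k$. Proposition~\ref{Prop:Expected} gives
$$kz-q+4e-4k\le kz+4k(m-4)-4k(m-3),$$
which is the claim.

$b)$ \emph{We have $q\ge3e+\frac56d$.} We take $k>e+d$. The kernel of $\ell_y$ on $V\otimes R$ is $(U\otimes R)\oplus U'$, where $U'$ has dimension $e$ and lies in $\epsilon^{k-e}V\otimes R$. The graphs of the maps $U\otimes R\to U'$ form a set of dimension $3e$ in $\Gr(3,V)(R)$. They are killed by $\ell_y$, and on each of them the discriminant of $\tau_y$ has order $d$.

The endomorphisms of $R^3$ with discriminant of order $d$ have codimension at least $\frac56d$. Indeed, the characteristic polynomial map $\mathrm{End}(R^3)\to R^3$ is flat \cite[Appendix]{Mus01}, and the discriminant of monic cubics, being the product of a cusp and a line, has log canonical threshold $\frac56$. Proposition~\ref{Prop:Expected} gives
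$$kz-q+3e\le kz+3k(m-3)-3k(m-3)-\tfrac56d,$$
which is the claim.

Combining the two, $q\ge\frac13\cdot4e+\frac23\bigl(3e+\frac56d\bigr)=\frac59(6e+d)$.
\end{proof}

\section{Triple covers with two fibrations}\label{Sec:Triple}
We fix a general $\theta\in\T$. Let $\pi\colon Y\to P$ be the triple cover given by $\chi_y(w)=0$ in the total space of $\OO_P(m-2)$, and let $L=\pi^*\OO_P(1)$. The group $G$ acts on $Y$, and we put
$$X=Y/G.$$
By Proposition~\ref{Prop:Disc}, the divisor $\Delta$ is reduced, so the connected hypersurface $Y$ is normal and irreducible. The ramification divisor $\mathrm{Ram}=\{\chi'_y(w)=0\}$ has class $2(m-2)L$, whence
$$-K_Y=IL.$$

Let $E$ be a prime divisor over $Y$. The restriction of $v_E$ to $\C(P)$ is an integral multiple of the valuation of a prime divisor over $P$. We write $A_P(E)$ for the same multiple of its log discrepancy, so that $A_P(E)=A_Y(E)+v_E(\mathrm{Ram})$. The discriminant of a monic polynomial is divisible by the square of its derivative at a root, so $2\,\mathrm{Ram}\le\pi^*\Delta$. Proposition~\ref{Prop:Disc} then gives $v_E(\mathrm{Ram})\le\frac9{10}A_P(E)$, that is,
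\begin{equation}\label{Eq:Compare}
A_Y(E)\ge\tfrac1{10}A_P(E).
\end{equation}

The first fibration of $Y$ comes from the scheme
$$W=\bigl\{(y,S)\in P\times\Gr(2,V)\mid\ell_y(S)=0,\ \tau_y(\textstyle\bigwedge^2S\otimes S)=0\bigr\}.$$
By \eqref{Eq:phi}, if $\ell_y$ is surjective, the fibre of $W$ over $y$ consists of the $\phi_y$-stable planes of $U_y$. Let $H$ be the Pl\"ucker class on $W$.

\begin{lemma}\label{Lem:W}
$(1)$ The scheme $W$ is a locally factorial variety of dimension $n$, smooth outside codimension $\nu$.

$(2)$ The projection $W\to P$ factors through a birational morphism $W\to Y$ that contracts no divisor.

$(3)$ The projection $W\to\Gr(2,V)$ is generically a $\p^{I-1}$-bundle, and $\Cl(Y)=\Cl(W)=\Z L\oplus\Z H$.
\end{lemma}
\begin{proof}
$(1)$ The scheme $W$ is the zero locus of a section of $\E$, whose rank is $2m-4=\dim\Gr(2,V)$. It is smooth of dimension $n$ where $c(x)=0$, by Bertini's theorem. The rest has dimension at most $n-\nu$, by Proposition~\ref{Prop:Expected}. So $W$ is a local complete intersection that is regular in codimension three, and is thus locally factorial \cite[XI, 3.14]{SGA2}. Its fibres over $\Gr(2,V)$ are linear subspaces of $P$ of dimension at least $I-1$. Hence $W$ is connected, and therefore irreducible.

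$(2)$ Over $P\setminus\Delta$, we send $S$ to the eigenvalue of $\phi_y$ on $U_y/S$. This is a birational map to $Y$, and it is a morphism because $W$ is normal and $\pi$ is finite. Suppose that $(y,S)$ is not isolated in its fibre over $P$. There are two cases.

If $\ell_y$ is not surjective, there is a flag $S\subset U\subset\ker\ell_y$ with $\dim U=4$. The variety of flags of this type in $V$ has dimension $4(m-3)$, and we impose $4(m-3)+2$ conditions on the fibre of $\E$.

If $\ell_y$ is surjective, there is a line $S_1\subset S$ such that $\phi_y|_{U_y}\in\C\,\mathrm{id}+\Hom(U_y,S_1)$. The variety of flags $S_1\subset S\subset U$ has dimension $3(m-3)+3$, and we impose $3(m-3)+5$ conditions.

By Proposition~\ref{Prop:Expected}, both loci have dimension at most $n-2$.

$(3)$ Over a dense open subset of $\Gr(2,V)$, the fibres have dimension $I-1$ and form a projective bundle $W^0$, with class group $\Z L\oplus\Z H$. The other fibres are larger, so they lie over a subset of codimension at least two.

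Suppose that $W\setminus W^0$ contains a prime divisor $D$, which is Cartier by (1). Every fibre is a projective space and contains a limit of lines from fibres of $W^0$. So $D$ is numerically trivial on every fibre. Cutting $W$ by $I-1$ general very ample divisors, we get a normal variety that is generically finite over $\Gr(2,V)$. On it, $D$ is effective, non-zero, exceptional and relatively numerically trivial. This contradicts the negativity lemma \cite[Lemma~3.39]{KM98}.
\end{proof}

\begin{proposition}\label{Prop:Sing}
The variety $Y$ is terminal, and $X$ is a Fano variety that satisfies $(1)$, $(2)$ and $(3)$ of Theorem~\ref{Thm:Fano}.
\end{proposition}
\begin{proof}
Let $\Sigma\subset Y$ be the union of the image of $\mathrm{Sing}(W)$ and of the points with non-trivial stabiliser. It has codimension at least $\nu$. In particular $Y\to X$ is \'etale in codimension one, so $X$ is Fano. The group $G$ fixes $L$ and $H$, so $\Cl(X)_\Q=\Cl(Y)_\Q$, which gives (1).

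Let $\bar E$ be a prime divisor over $X$, and let $E$ be a prime divisor over $Y$ above it, with ramification index $e\le\gamma$. Then $v_E$ restricts to $ev_{\bar E}$, and $A_Y(E)=eA_X(\bar E)$ \cite[proof of Proposition~5.20]{KM98}.

Suppose that $E$ is exceptional. If its centre lies in $\Sigma$, then $A_P(E)\ge\nu$, so $A_Y(E)\ge2\gamma$ by \eqref{Eq:nu} and \eqref{Eq:Compare}. Otherwise $e=1$, and by Lemma~\ref{Lem:W} the divisor $E$ is exceptional over the smooth locus of $W$, so $A_Y(E)=A_W(E)\ge2$. This proves (2), and shows that $Y$ is terminal.

Let $D\sim_\Q IL$ be the pull-back of an effective $\Q$-divisor of class $-K_X$. The divisor $\pi_*D$ is $G$-invariant of degree $3I\le9$, and $D\le\pi^*\pi_*D$. By Lemma~\ref{Lem:Alpha} and \eqref{Eq:Compare},
$$v_E(D)\le\tfrac{18}rA_P(E)\le\tfrac{180}rA_Y(E)=\tfrac1\alpha A_Y(E).$$
Dividing by $e$ gives (3).
\end{proof}

The second fibration uses eigenvectors instead of stable planes. Let $Y^0\subset Y$ be the set of smooth points $(y,w)$ such that $\ell_y$ is surjective. Its complement has codimension at least two. At a point of $Y^0$, the endomorphism $w-\phi_y$ of $U_y$ has rank $2$, since otherwise its determinant would vanish to order two. Let $v$ span its kernel. By \eqref{Eq:phi}, the form $u\mapsto\tau_y(v\wedge u,v)$ vanishes on $U_y$. There is thus a unique $\lambda\in\Lambda^*$ such that
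\begin{equation}\label{Eq:Second}
\ell_y(v)=0,\qquad\tau_y(v\wedge u,v)=\lambda(\ell_y(u))\quad\text{for all }u\in V.
\end{equation}
The pair $(v,\lambda)$ defines a $G$-equivariant morphism from $Y^0$ to the weighted projective space
$$Q=\p(1^m,2^{m-3}),$$
which has dimension $2m-4$. Let $H'\in\Cl(Y)$ be the pull-back of $\OO_Q(1)$.

\begin{lemma}\label{Lem:Q}
The map $Y\dashrightarrow Q$ is dominant, and its general fibres map birationally onto linear subspaces of $P$ of dimension $I-1$. The classes $H$ and $H'$ are not big.
\end{lemma}
\begin{proof}
For fixed $(v,\lambda)$, it suffices to impose \eqref{Eq:Second} for $u$ in a complement of $v$. We get $(m-3)+(m-1)$ linear equations in $y$, which define a subspace of $P$ of dimension at least $I-1$. Over a smooth dense open subset of the image of $Y^0$, these subspaces form a $\p^{k-1}$-bundle $Z$, with $k\ge I$. If $y\notin\Delta$ satisfies \eqref{Eq:Second}, then $v$ is an eigenvector of $\phi_y|_{U_y}$, by \eqref{Eq:phi}. Taking its eigenvalue defines a birational map $p\colon Z\to Y$, which is a morphism because $\pi$ is finite.

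As $Y$ is terminal, $K_Z=p^*K_Y+\sum a_iE_i$, where the sum is over all $p$-exceptional divisors and $a_i>0$. Intersecting with a general line $\Gamma$ of a general fibre gives
$$-k=-I+\sum a_i(E_i\cdot\Gamma).$$
Hence $k=I$, the map is dominant by a dimension count, and $\Gamma$ misses the $E_i$. The line $\Gamma$ also misses any given subset of codimension two in $Z$, so $p(\Gamma)\subset Y^0$. These curves cover a dense subset of $Y$ and have degree $0$ for $H'$, so $H'$ is not big. The class $H$ is not big by Lemma~\ref{Lem:W}.
\end{proof}

\begin{lemma}\label{Lem:Orient}
We have $H+H'=(3m-7)L$, and every automorphism of $X$ preserves the orientations of $\Cl(X)_\Q/\Q K_X$.
\end{lemma}
\begin{proof}
Let $\U$ be the kernel of $\ell\colon V\otimes\OO_P\to\Lambda\otimes\OO_P(1)$, whose determinant is $\OO_P(3-m)$. On $Y^0$, let $\mathcal S\subset\pi^*\U$ be the bundle of images of $w-\phi$. These are the planes of Lemma~\ref{Lem:W}, so $\det\mathcal S=-H$. Taking determinants in the exact sequence
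$$0\to\OO(-H')\to\pi^*\U\xrightarrow{\,w-\phi\,}\mathcal S\otimes\OO((m-2)L)\to0$$
gives the first assertion.

For $D\in\Cl(Y)_\Q$, put $\deg D=D\cdot L^{n-1}$. Outside codimension two, we have $\pi_*(\pi^*\U/\mathcal S)=\U$, with $w$ acting by $\phi$. Moreover $\pi_*\OO_Y=\OO\oplus\OO(2-m)\oplus\OO(4-2m)$. By Riemann--Roch over a general line of $P$, the class $H-(m-3)L$ of $\pi^*\U/\mathcal S$ has degree $(3-m)+3(m-2)$. Therefore
$$\deg L=3,\qquad\deg H=5m-12,\qquad\deg H'=4m-9.$$

An automorphism of $X$ fixes $L$, and preserves the degree and a lattice in $\Cl(X)_\Q$. If it reverses the orientation, it thus acts by $D\mapsto\frac23\deg(D)L-D$. It then sends the effective class $H'$ to $H-\frac{m-3}3L$. This is impossible, since $H$ is not big.
\end{proof}

\begin{proposition}\label{Prop:Image}
The variety $X$ is rational, it is an orientable wall, and $[X]$ belongs to the image of $\Phi$.
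\end{proposition}
\begin{proof}
Recall the no-name lemma: if a finite group acts faithfully on a variety $T$, every equivariant vector bundle on $T$ is equivariantly trivial over a dense open subset.

The varieties $\Gr(2,V)$ and $Q$ have $G$-stable affine charts isomorphic to the representations $\Hom(\C^2,\Lambda\oplus\C)$ and $\Lambda\oplus\C^2\oplus\Lambda^*$. Both contain the faithful reflection representation $C_r\oplus C_{r+1}$, whose quotient is an affine space. By the no-name lemma, $B_1=\Gr(2,V)/G$ and $B_2=Q/G$ are rational. By the same lemma, together with Lemmas~\ref{Lem:W} and~\ref{Lem:Q}, both fibrations $X\dashrightarrow B_i$ are birational to the projection
$$\p^{2m-4}\times\p^{I-1}\to\p^{2m-4}.$$
So $X$ is rational, and we regard it as a model. It is an orientable wall by Proposition~\ref{Prop:Sing} and Lemma~\ref{Lem:Orient}. Moreover, some $f\in\Bir(\p^n)$ sends the first fibration onto the second.

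Let $N_i$ be the pull-back of a very ample system of $B_i$. The classes of $N_1$ and $N_2$ on $X$ are positive multiples of $H$ and $H'$. They are not big, and they have opposite non-zero signs by Lemma~\ref{Lem:Orient}. Hence $d(N_1,N_2)=\pm[X]$ by Lemma~\ref{Lem:Cross}. Both $N_2$ and $fN_1$ are pulled back from $B_2$, so $d(N_2,fN_1)=0$ by Lemma~\ref{Lem:Base}. Thus $\Phi(f)=d(N_1,fN_1)=\pm[X]$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{Thm:Fano}$]
By Propositions~\ref{Prop:Sing} and~\ref{Prop:Image}, it only remains to count isomorphism classes. A given $X$ has finitely many covers $Y$ of degree $\gamma$ that are \'etale in codimension one. The variety $Y$ determines $L$, and thus $\pi$ up to $\GL(C)$. The sheaf $\U$ is the push-forward of one of the countably many reflexive sheaves of rank one on $Y$. Finally, as $\ell$ is surjective outside codimension four, we have a minimal free resolution
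$$0\to\Lambda^*\otimes\OO_P(-1)\to V^*\otimes\OO_P\to\U^*\to0,$$
so $\U$ determines $\ell$ up to $\GL(V)\times\GL(\Lambda)$.

The tensors $\ell$ that give $X$ therefore lie in countably many subvarieties of dimension at most $3(n+1)^2$. The space of all $\ell$ has dimension at least $s(n+1)m$, which is larger. A complex variety is not a union of fewer than $2^{\aleph_0}$ proper subvarieties, so the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{Thm:Main}$ for large $n$]
We take $\alpha=5$, so that $\gamma<10^{9900}$ and \eqref{Eq:nu} holds for $n\ge10^{40000}$. The homomorphism $\Phi$ of Proposition~\ref{Prop:Phi} vanishes on $\Imp_n$. Its image is a subgroup of a free abelian group, hence is free. It contains $2^{\aleph_0}$ distinct basis elements $[X]$, and $\Bir(\p^n)$ has cardinality $2^{\aleph_0}$. This gives (1), which implies (2).
\end{proof}

\section{Dimension four and K3 surfaces}\label{Sec:Four}
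In this section $n=4$, and $S$ denotes a projective K3 surface of Picard number one. Such a surface has no rational fibration in curves of genus at most one. Indeed, it is not uniruled, and by adjunction a pencil of genus one would have no base point and would give an isotropic class.

We say that a threefold has \emph{type $S$} if it has a dominant rational map to $S$ whose general fibres are irreducible rational curves. The surface $S$ is then determined by the threefold, as its maximal rationally connected quotient. For two models $X,X'$, let $c_S(X,X')$ be the number of prime divisors of type $S$ on $X'$ that are exceptional over $X$, minus the number of those on $X$ that are exceptional over $X'$. As in Proposition~\ref{Prop:Phi}, the formula
$$\Psi(f)=\sum_Sc_S(X,fX)[S]$$
does not depend on $X$ and defines a homomorphism on $\Bir(\p^4)$. It is a projection of the motivic invariant of \cite{LS24}.

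The division into horizontal and vertical parts used below is due to Lin and Shinder \cite{LS25}, who also prove vanishing results for these parts, in particular for the horizontal one in relative dimension at most two.

\begin{proposition}\label{Prop:Psi}
The homomorphism $\Psi$ vanishes on $\Imp_4$.
\end{proposition}
\begin{proof}
Let $f$ preserve a fibration with base $B$. If the fibres are as in Lemma~\ref{Lem:Function}, we replace it with the fibration over a curve given by an invariant function. If they are then uniruled but not rationally connected, or are surfaces of Kodaira dimension one, we pass to the relative maximal rationally connected fibration or to the relative Iitaka fibration. Both are preserved by $f$. We can thus assume that the very general fibre is one of the following:
\begin{enumerate}[(i)]
\item a rationally connected variety;
\item a curve of genus one;
\item a surface of Kodaira dimension zero that is not birational to a K3 surface of Picard number one;
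\item a threefold that is not uniruled.
\end{enumerate}
Fix $S$ and put $k=\C(B)$. A divisor is \emph{horizontal} if its valuation is trivial on $k$, and \emph{vertical} otherwise. As $f$ preserves this partition, we have $c_S(X,fX)=c^{\mathrm h}+c^{\mathrm v}$, where each term is independent of $X$.

$a)$ \emph{We have $c^{\mathrm v}=0$.} We choose the models so that $X\to B$ is a morphism of smooth varieties. For a divisorial valuation $w$ of $k$, let $n_X(w)$ be the number of divisors of type $S$ on $X$ that lie over $w$. It suffices to find a function $n_*$, invariant under $\bar f$, such that $n_X-n_*$ has finite support. Indeed, we then have
$$c^{\mathrm v}=\sum_w(n_{fX}-n_*)(w)-\sum_w(n_X-n_*)(w)=0.$$

With finitely many exceptions, the vertical prime divisors $E\subset X$ correspond bijectively to the prime divisors $D\subset B$, and a general fibre $F$ of $E\to D$ is a smooth fibre of $X\to B$. If the fibres are rational curves, such an $E$ has type $S$ exactly when $D$ is birational to $S$. Every divisorial valuation of $k$ with residue field $\C(S)$ is a divisor on $B$, because exceptional divisors over a smooth variety are ruled. We take for $n_*$ the characteristic function of these valuations.

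In all other cases we take $n_*=0$, and show that such an $E$ never has type $S$. This is clear if $F$ is rationally connected of dimension at least two, and in case (iv).

In case (iii), the surface $F$ is not uniruled, so it would dominate $S$. Its transcendental lattice would have rank at least $21$, so $F$ would be birational to a K3 surface of Picard number one. The same would then hold for the very general fibre, which is excluded.

In case (ii), the curves $F$ would map onto a covering family of curves of geometric genus one in $S$. Such curves move in dimension at most one on a K3 surface, so the images are parametrised by a curve $T$. Only finitely many of them pass through a general point of $S$. The map $E\dashrightarrow T$ is thus constant on the general fibres of $E\dashrightarrow S$, and it induces a fibration of $S$ in curves of genus one. This is impossible.

$b)$ \emph{We have $c^{\mathrm h}=0$.} This number only depends on the generic fibres $X_k$ and $X'_k$ of $X$ and $fX$. The second is the twist of the first by the automorphism of $k$ induced by $f$. If the fibres are curves or are not uniruled, we choose $X_k$ to be a smooth curve or a minimal model. Then $X_k\dashrightarrow X'_k$ is an isomorphism in codimension one.

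If the fibres are rational surfaces, we choose $X_k$ smooth and minimal. Then $c^{\mathrm h}$ counts, with signs, the centres with residue field $\C(S)$ in a factorisation of $X_k\dashrightarrow X'_k$ into blow-ups and blow-downs. If $K_{X_k}^2\le4$, we decompose the map into Sarkisov links. By \cite[Theorem~2.6]{Isk96}, each link is an isomorphism, or has isomorphic centres on its two sides, or has a single centre, which is a $k$-point. As $B$ is unirational, $k\not\simeq\C(S)$, and so $c^{\mathrm h}=0$.

If $K_{X_k}^2\ge5$, the signed sum of the centres is the difference of the virtual N\'eron--Severi sets of $X_k'$ and $X_k$ \cite[Section~5]{LSZ23}. These are formal combinations of finite extensions of $k$, attached intrinsically to the surfaces. They are twists of each other, so they contain $\C(S)$ the same number of times. Again $c^{\mathrm h}=0$.

Finally, if the fibres are rationally connected threefolds, we choose $X_k$ smooth. Then $c^{\mathrm h}$ counts, with signs, the $k$-curves with function field $\C(S)$ among the centres of a weak factorisation. Their geometric components have genus at least two. By \cite[proof of Proposition~2.6]{LS24}, the signed sum of the Jacobians of all the centres is the difference of the intermediate Jacobians $[J(X'_k)]-[J(X_k)]$, in the free abelian group on indecomposable principally polarised abelian varieties over $k$. Moreover, a curve whose geometric components have genus at least two is determined by its Jacobian. Hence $c^{\mathrm h}=j(X'_k)-j(X_k)$, where $j$ counts the factors of the intermediate Jacobian that are Jacobians of $k$-curves with function field $\C(S)$. This number is invariant under twisting, so $c^{\mathrm h}=0$.
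\end{proof}

\begin{proof}[Proof of Theorem~$\ref{Thm:Main}$ for $n=4$]
Let $S\subset\p^7$ be a very general K3 surface of degree $12$, and project it to $\p^4$ from three general points of $S$. By \cite[Theorems~2.1 and~3.1]{HL18}, the quartics through the image define an element $\psi\in\Bir(\p^4)$. Its graph is the blow-up of this image, and is also the blow-up of a surface birational to the unique Fourier--Mukai partner $S'\not\simeq S$ of $S$. Hence $\Psi(\psi)=\pm([S]-[S'])$.

There are $2^{\aleph_0}$ disjoint pairs $\{S,S'\}$, so the image of $\Psi$ is free abelian of rank $2^{\aleph_0}$. We conclude by Proposition~\ref{Prop:Psi}.
\end{proof}

\end{document}
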